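\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\renewcommand{\O}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ext}{\mathcal{E}xt}
\newcommand{\RHom}{R\mathcal{H}om}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\ch}{\textup{ch}}
\newcommand{\td}{\textup{td}}
\newcommand{\tr}{\textup{tr}}
\newcommand{\pr}{\textup{pr}}
\newcommand{\id}{\textup{id}}
\newcommand{\vir}{\textup{vir}}
\newcommand{\Div}{\textup{div}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
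\newtheorem{remark}{Remark}

\begin{document}

\title[A splitting principle for virtual classes]{A splitting principle for virtual classes of stable pairs and sheaves\\ {\footnotesize (with applications to the Segre--Verlinde correspondence)}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compute the cobordism ring of quasi-smooth moduli spaces of sheaves and complexes, equipped with their tautological classes and their Ext complex. It is a polynomial ring, freely generated by Milnor hypersurfaces. Thus each such moduli space, for example a space of stable pairs on a rationally connected 3-fold, has the same universal descendent integrals as a combination of products of Milnor hypersurfaces. The coefficients are integers when the underlying variety has only $(p,p)$-cohomology.

There are two applications. The first is a converse to the Virasoro conjecture: the Virasoro constraints generate all universal linear relations between descendent integrals. The second is a Riemann--Roch formula without denominators, which gives a Segre--Verlinde correspondence in every dimension.
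\end{abstract}

\maketitle

\section{Introduction}

\subsection{Linear moduli spaces}

Let $X$ be a smooth projective variety over $\CC$. Let $\bM$ be a quasi-smooth derived scheme of virtual dimension $d\geq 0$ whose classical truncation $M$ is projective. We write $\TT$ and $\LL$ for its tangent and cotangent complexes. Let $\FF$ be a perfect complex on $\bM\times X$, all of whose fibers $F$ have the same Chern character. Denoting by $\pi$ any projection which forgets $X$, we put
\[\E=R\pi_\ast\RHom(\FF,\FF).\]
The Atiyah class of $\FF$ gives the Kodaira--Spencer map $\kappa\colon\TT[-1]\to\E$.

\begin{definition}\label{def: linear}
We call $M$ a linear moduli space on $X$ if
\[(\kappa,\id)\colon \TT[-1]\oplus\O_{\bM}\to\E\]
is an isomorphism, and a class $E_0\in K(X)$ with $\chi(E_0,F)=1$ is given.
\end{definition}

Fine moduli spaces with obstruction theory $\textup{Ext}^\ast(F,F)$ are linear; see \cite{TVa,STV} for the derived structures. Examples are:
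\begin{enumerate}
\item the spaces of stable pairs $P_n(X,\beta)$ of \cite{PT}, where $X$ is any 3-fold with $H^{>0}(\O_X)=0$ and $\FF$ is the universal two-term complex;
\item fine projective moduli spaces of stable sheaves or complexes with $\textup{Ext}^{\geq 3}(F,F)=0$, on a variety of any dimension.
\end{enumerate}

\subsection{Universal descendents}

Fix classes $E_1,\dots,E_m\in K(X)$. The tautological classes are
\[V_i=R\pi_\ast\RHom(E_i,\FF),\qquad r_i=\textup{rk}\,V_i,\qquad 0\leq i\leq m.\]
On $M\times M$ we have the Ext complex $\Ext=R\pi_\ast\RHom(\FF_2,\FF_1)$, where the index records the factor from which $\FF$ is pulled back.

As in \cite{Mor}, descendents must be indexed by Hodge degrees. Let $H^\ast(M,\CC)=\bigoplus I^{p,q}$ be Deligne's bigrading. For a class $\alpha$ on $M\times M$, let $[\alpha]_{a,b}$ be its component in $I^{a,\ast}\otimes I^{b,\ast}$. We define
\[\tau_{i,k}=k!\,\ch_k(V_i),\qquad \theta_{a,b}=(-1)^b\,a!\,b!\,\Delta^\ast[\ch(\Ext)]_{a,b}.\]
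In particular $\tau_{i,0}=r_i$ and $\theta_{0,0}=1-d$. We extend the notation to power series by
\[\tau_i\Big(\sum h_kx^k\Big)=\sum h_k\tau_{i,k},\qquad \theta\Big(\sum h_{ab}x^ay^b\Big)=\sum h_{ab}\theta_{a,b}.\]
Thus $x$ and $y$ play the role of Chern roots of the target and of the source. For example, $k!\,\ch_k(T^{\vir})=-\theta((x-y)^k)$ for $k\geq1$.

\begin{definition}
For fixed $d,r_1,\dots,r_m$, the algebra of universal descendents $\UU$ is the graded polynomial $\CC$-algebra on the symbols $\theta_{a,b}$ of degree $a+b\geq1$ and $\tau_{i,k}$ of degree $k\geq1$, where $1\leq i\leq m$.
\end{definition}

We use the same symbols for elements of $\UU$, or of its completion, and for their values in $H^\ast(M)$. For $k\geq-1$, let $R_k$ be the derivation given by
\[R_k\tau_{i,j}=j\,\tau_{i,j+k},\qquad R_k\theta_{a,b}=a\,\theta_{a+k,b}+b\,\theta_{a,b+k}.\]
We say that $D$ has weight $\nu$ if $R_{-1}D=\nu D$. The descendents of weight $0$ do not change when $\FF$ is twisted by a line bundle from $M$, so their integrals are invariants of the moduli problem.

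Up to coefficients, these integrals include all virtual Chern numbers. If $H^\ast(X)$ is spanned by algebraic classes, then for suitable $E_i$ they include the whole descendent theory.

\subsection{The splitting principle}

Let $H_{a,b}\subseteq\PP^a\times\PP^b$ be the Milnor hypersurface $\sum_{j\leq\min(a,b)}\alpha_j\beta_j=0$. It is a moduli space of representations of the quiver
\[2\xrightarrow{\ \beta_0,\dots,\beta_b\ }0\xrightarrow{\ \alpha_0,\dots,\alpha_a\ }1\]
with that single relation and with dimension vector $(1,1,1)$. The universal bundles are $U_0=\O$, $U_1=\O(1,0)$ and $U_2=\O(0,-1)$.

\begin{definition}
A Milnor space is a finite product of factors of the following two kinds:
\begin{enumerate}
\item $H_{a,b}$, with $a\geq2$ and $b\geq0$;
\item $P_{i,k}$, with $1\leq i\leq m$ and $k\geq 1$, which is a copy of $H_{k+1,0}\cong\PP^k$ labelled by $i$.
\end{enumerate}
We regard it as a moduli space for the quiver obtained by identifying the vertices $0$ of all the factors. Its tautological classes are $V_0=U_0$ and $V_i=r_iU_0+\sum(U_1-U_0)$, where the sum runs over the factors labelled by $i$.
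\end{definition}

Milnor spaces are linear moduli spaces (section \ref{subsec: milnor}). Our main result says that they account for all the others.

\begin{theorem}\label{splitting}
Let $M$ be a linear moduli space on $X$ of virtual dimension $d$, with tautological classes $V_1,\dots,V_m$. There are numbers $n_H\in\CC$, indexed by the Milnor spaces $H$ of dimension $d$, such that
\[\int_{[M]^{\vir}}D=\sum_H n_H\int_H D\]
for every $D\in\UU$ of weight $0$. If $X$ has only $(p,p)$-cohomology, the $n_H$ can be taken to be integers.
\end{theorem}

So a universal linear identity can be proved for all linear moduli spaces by checking it on Milnor spaces. For varieties with only $(p,p)$-cohomology, the same is true of congruences.

\subsection{The cobordism ring}

Theorem \ref{splitting} follows from the computation of a universal genus. Following \cite{BLM}, we extend the integral to descendents of arbitrary weight by
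\begin{equation}\label{bracket}
\langle D\rangle_M=\sum_{j\geq0}(-1)^j\int_{[M]^{\vir}}\ch_j(V_0)\,R_{-1}^jD.
\end{equation}
This is the usual integral if $D$ has weight $0$, or if $V_0=\O$. Consider the power series
\[u(x,y)=1+\sum_{a\geq0,\,b\geq1}u_{ab}\,x^ay^b,\qquad w_i(x)=1+\sum_{k\geq1}w_{ik}\,x^k\]
over the ring $\Lambda=\ZZ[u_{ab},w_{ik}]$, graded by $\deg u_{ab}=a+b$ and $\deg w_{ik}=k$. We put
\begin{equation}\label{genus}
\mathsf e(u,w)=\exp\Big(\theta(\log u)+\sum_{i=1}^m\tau_i(\log w_i)\Big),\qquad \Phi(M)=\langle\mathsf e(u,w)\rangle_M\in\Lambda_d\otimes\CC.
\end{equation}

\begin{theorem}\label{ring}
The genus $\Phi$ has the following properties.
\begin{enumerate}
\item[(i)] $\Phi(M)$ determines $\langle D\rangle_M$ for every $D\in\UU$.
\item[(ii)] If $X$ has only $(p,p)$-cohomology, then $\Phi(M)\in\Lambda$.
\item[(iii)] $\Phi$ is multiplicative on Milnor spaces. The ring $\Lambda$ is freely generated over $\ZZ$ by the elements $\Phi(H_{a,b})$, $a\geq2$, $b\geq0$, and $\Phi(P_{i,k})$.
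\item[(iv)] Let $G$ be the formal group law of complex cobordism. The homomorphism $\Lambda\to MU_\ast$ defined by
\[u(x,y)\mapsto\frac{x-_Gy}{x-y},\qquad w_i(x)\mapsto1,\]
extended $\CC$-linearly, sends $\Phi(M)$ to the virtual cobordism class of $M$.
\end{enumerate}
\end{theorem}

The virtual cobordism class is the class whose Chern numbers are those of $T^{\vir}$; for stable pairs it was studied by Shen \cite{Shen}.

Theorem \ref{ring} is the analogue for moduli of sheaves of the theorems of Milnor and Quillen on $MU_\ast$ \cite{Mil,Qui}. Milnor hypersurfaces also generate $MU_\ast$, but there they satisfy relations which express that $G$ is a commutative group law. Once the Ext complex is remembered, the generators in (iii) satisfy no relations.

\subsection{Completeness of the Virasoro constraints}

The Virasoro operators are
\[L_k=R_k+\sum_{a+b=k}\theta_{a,b},\qquad k\geq-1.\]
Virasoro constraints for stable pairs were conjectured in \cite{Pan,MOOP}. Moreira \cite{Mor} extended them to 3-folds with non-$(p,p)$-cohomology, and proved them for Hilbert schemes of points on surfaces with $b_1=0$ and for lines on a cubic 3-fold. The form above is due to Bojko, Lim and Moreira \cite{BLM}. It is natural to ask whether these constraints are part of a larger system of universal relations. They are not.

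\begin{theorem}\label{complete}
Let $D\in\UU_d$ have weight $0$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\int_{[M]^{\vir}}D=0$ for all linear moduli spaces of virtual dimension $d$ and all tautological classes of ranks $r_1,\dots,r_m$;
\item[(b)] $\int_HD=0$ for all Milnor spaces $H$ of dimension $d$;
\item[(c)] $D\in\sum_{k\geq1}L_k(\UU_{d-k})$.
\end{enumerate}
\end{theorem}

\subsection{The Segre--Verlinde correspondence}

Johnson \cite{Joh} and Marian, Oprea and Pandharipande \cite{MOP} conjectured that Euler characteristics of line bundles on Hilbert schemes of points of a surface are equal to integrals of tautological Chern classes. G\"ottsche and Mellit \cite{GM} proved this using Macdonald polynomials, and G\"ottsche and Kool \cite{GK} conjectured a version in higher rank. We show that a correspondence of this kind holds on every linear moduli space.

Let $W$ be a product of Adams operations $\psi^aV_i$ and powers $(\det V_i)^a$, with $a\in\ZZ$. These factors have Chern characters of weights $a$ and $ar_i$. Define $\zeta(W)$ multiplicatively by
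\[\zeta(\psi^aV_i)=\tau_i((1+x)^a),\qquad\zeta(\det V_i)=c(V_i).\]
In other words, $\zeta$ is the Chern character with $e^x$ replaced by $1+x$. Put
\[\mathsf J=\exp\big(-\theta(\log(1+x))\big).\]

\begin{theorem}\label{RR}
Let $M$ be a linear moduli space. If $\ch(W)$ has weight $0$, then
\begin{equation}\label{eq: RR}
\chi(M,W\otimes\O^{\vir})=\int_{[M]^{\vir}}\zeta(W)\,\mathsf J.
\end{equation}
Moreover, for every $b\geq0$,
\begin{equation}\label{eq: chiy}
(-1)^b\chi(M,\wedge^b\Omega^{\vir}\otimes\O^{\vir})=\int_{[M]^{\vir}}\Delta^\ast[c_d(-\Ext)]_{d-b,b}.
\end{equation}
\end{theorem}

\begin{corollary}\label{SV}
Suppose that $X$ has only $(p,p)$-cohomology. Let $F$ be a fiber of $\FF$, and let $E\in K(X)$ satisfy $\chi(E,F)=0$. Then
\[\chi\big(M,\det R\pi_\ast\RHom(E,\FF)\otimes\O^{\vir}\big)=\int_{[M]^{\vir}}c_d\big(R\pi_\ast\RHom(E-F,\FF)\big).\]
\end{corollary}

The passage from $E$ to $E-F$ accounts for the shift of ranks observed in \cite{Joh,MOP,GK}. Formula \eqref{eq: chiy} is a virtual Lefschetz formula. For many smooth moduli spaces $c_d(-\Ext)$ is the class of the diagonal \cite{ES}. This fails for virtual classes in general, but the graded trace is still the expected one.

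\begin{remark}
The results have three limitations. Definition \ref{def: linear} excludes trace-free obstruction theories when $H^{>0}(\O_X)\neq0$. We prove integrality only in the $(p,p)$ case. Finally, theorem \ref{complete} concerns relations common to all linear moduli spaces; a smaller class, such as stable pairs alone, may satisfy more.
\end{remark}

\subsection{Plan of the paper}

The proofs need the Virasoro constraints for all linear moduli spaces. The published proofs treat particular geometries \cite{MOOP,Mor,BLM,Boj,LM}, so we derive the constraints in section \ref{sec: loop}. In section \ref{sec: coordinates} we integrate them to an action of the group of formal changes of coordinate, and find a slice for that action. Section \ref{sec: proofs} proves theorems \ref{splitting}, \ref{ring} and \ref{complete}. Section \ref{sec: RR} proves theorem \ref{RR} and checks it on the cubic 3-fold.

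\section{Integration by parts on the loop space}\label{sec: loop}

The aim of this section is the following statement.

\begin{proposition}\label{primary}
Let $M$ be a linear moduli space. Then $\langle L_kD\rangle_M=0$ for all $k\geq1$ and $D\in\UU$.
\end{proposition}

The argument is modelled on the Schwinger--Dyson equations of matrix models. We integrate by parts against a translation invariant measure on the derived loop space. The interpretation of the Todd class as such a measure is due to Markarian \cite{Mar}; see \cite{KP} for its history.

\subsection{Hochschild homology}

Let $Z$ be a separated derived scheme of finite type and put $\A=\Delta^\ast\Delta_\ast\O_Z$. This is the algebra of functions on the loop space of $Z$, and $HH_\ast(Z)=H^{-\ast}(Z,\A)$. For a perfect complex $V$, restrict the canonical map
\[\epsilon\colon\pr_2^\ast V\to\Delta_\ast V=\pr_1^\ast V\otimes\Delta_\ast\O\]
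to the diagonal. The result is the monodromy $g_V$, an automorphism of $V\otimes\A$. Going $a$ times around a loop defines a ring endomorphism $\psi^a$ of $HH_\ast(Z)$, for each $a\in\ZZ$. We use the following standard facts \cite{TV,BZN,KP,Mar}.
\begin{enumerate}
\item[(H1)] The categorical Chern character is $\ch(V)=\tr(g_V)$. Hence $\psi^a\ch(V)=\tr(g_V^a)=\ch(\psi^aV)$.
\item[(H2)] $HH_\ast$ satisfies the K\"unneth formula. If $Z$ is proper and quasi-smooth, the functor $R\Gamma$ induces a map $I_Z\colon HH_\ast(Z)\to\CC$. For $W$ perfect on $Z\times Y$, the pushforward of $W$ to $Y$ has Chern character $(I_Z\otimes1)\ch(W)$.
\item[(H3)] For $X$ smooth and projective, the Hochschild--Kostant--Rosenberg isomorphism identifies the ring $HH_\ast(X)$ with $H^\ast(X,\CC)$. It identifies $\ch$ with the usual Chern character, $I_X$ with $\int_X(\,\cdot\,)\,\td(X)$, and $\psi^a$ with multiplication by $a^p$ on $H^{p,q}(X)$.
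\end{enumerate}

From now on $\A$ refers to $Z=\bM$, and $I=I_{\bM}$. We recall the definition of $I$. Let $\omega$ be the dualizing complex, and let
\[\eta\colon\Delta_\ast\O\to\pr_1^!\O=\pr_2^\ast\omega\]
be adjoint to the identification $\pr_{1\ast}\Delta_\ast\O=\O$. This map of kernels represents the unit of the adjunction between $R\Gamma$ and $(\,\cdot\,)\otimes\omega$. Then $I$ is $H^\ast(\Delta^\ast\eta)$ followed by the trace $H^0(\omega)\to\CC$.

The monodromy of $\FF$ along $\bM$ is a unit $g\in H^0(\E\otimes\A)$. It induces the monodromy of each $V_i$. Let $g_L$ and $g_R$ denote left and right multiplication by $g$ on $\E\otimes\A$. For integers $a,b,c$ we consider the functions
\begin{equation}\label{functions}
\tr(g^a\mid V_i)\qquad\text{and}\qquad\tr(g_L^bg_R^c\mid\E)
\end{equation}
in $HH_0(\bM)$, where $0\leq i\leq m$.

\begin{lemma}\label{comparison}
Let $f$ be a polynomial in the functions \eqref{functions}. Let $\bar f\in H^\ast(M)$ be the same polynomial in the classes $\tau_i(e^{ax})$ and $\theta(e^{bx+cy})$. Then
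\[I(f)=\int_{[M]^{\vir}}\bar f\cdot\td(T^{\vir}).\]
\end{lemma}

\begin{proof}
On $H^\ast(M,\CC)$, let $\psi^a$ be multiplication by $a^p$ on $I^{p,q}$. Since $\ch_j$ has type $(j,j)$, the identity $\psi^a\ch=\ch\,\psi^a$ holds in singular cohomology too. Choose a basis $\gamma_\alpha\in H^{p_\alpha,q_\alpha}(X)$. In each of the two theories write
\[\ch(\FF)=\sum_\alpha z_\alpha\otimes\gamma_\alpha,\qquad z_\alpha(a)=\psi^az_\alpha.\]

In both theories $z_\alpha(a)$ is polynomial in $a$. In singular cohomology this is clear. In Hochschild homology, $(\psi^a\otimes1)\ch(\FF)=\tr(g^ag_X)$, where $g_X$ is the monodromy along $X$, so it suffices to see that $g-1$ is nilpotent. Now $g-1$ has coefficients in the augmentation ideal $\mathcal I$ of $\A$, which lives in degrees $\leq-1$. Therefore $H^0(\E\otimes\mathcal I^{\otimes N})=0$ and $(g-1)^N=0$ for large $N$.

Next take integers $a_1,\dots,a_l\geq1$. On $\bM\times X^l$ consider the product over $j$ of the classes $\psi^{a_j}\FF$, pulled back using the $j$-th copy of $X$. We compute the Chern character of its pushforward to $X^l$ in two ways. One is (H2). The other is the virtual Grothendieck--Riemann--Roch theorem \cite{FG,CFK,LS}, which integrates the Chern character against $\td(T^{\vir})\cap[M]^{\vir}$. Comparing the coefficients of $\gamma_{\alpha_1}\otimes\dots\otimes\gamma_{\alpha_l}$, and cancelling $\prod a_j^{p_{\alpha_j}}$, gives
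\begin{equation}\label{zcomparison}
I\Big(\prod_jz_{\alpha_j}(a_j)\Big)=\int_{[M]^{\vir}}\prod_jz_{\alpha_j}(a_j)\cdot\td(T^{\vir}).
\end{equation}
By polynomiality this holds for all integers $a_j$.

Finally, on the diagonal the monodromies of $\Ext$ along the two factors are $g_L$ and $g_R^{-1}$. So the functions \eqref{functions} are
\[\psi^a\ch(V_i)\qquad\text{and}\qquad\Delta^\ast(\psi^b\otimes\psi^{-c})\ch(\Ext).\]
In singular cohomology these two expressions are $\tau_i(e^{ax})$ and $\theta(e^{bx+cy})$. By (H2), (H3) and Riemann--Roch along $X$, the first is a linear combination of the $z_\alpha(a)$ and the second is a linear combination of the $z_\alpha(b)z_\beta(c)$, with the same coefficients in both theories. The lemma now follows from \eqref{zcomparison}.
\end{proof}

\subsection{Divergences integrate to zero}

The cotangent complex of the diagonal map is $\LL[1]$. Let
\[\delta_0\colon\Delta_\ast\O\to\Delta_\ast\O\otimes\pr_1^\ast\LL[1]\]
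be the universal $\O_{\bM\times\bM}$-linear derivation. Its restriction to the diagonal is an $\O_{\bM}$-linear derivation $\delta\colon\A\to\A\otimes\LL[1]$.

The map $\delta_0$ is the universal Atiyah class: by definition of the Atiyah class $\textup{at}_V$ we have $\delta_0\circ\epsilon=\pr_1^\ast(\textup{at}_V)\circ\epsilon$. Restricting to the diagonal gives $\delta g_V=\textup{at}_V\circ g_V$. The same identity relative to $X$, applied to $\FF$, reads
\begin{equation}\label{MC}
\delta g=g_R\circ\kappa\colon\TT[-1]\to\E\otimes\A.
\end{equation}

Given $\xi\in H^0(\TT[-1]\otimes\A)$, we may view $\delta\xi$ as an endomorphism of the $\A$-module $\TT[-1]\otimes\A$. Let $\Div(\xi)\in HH_0(\bM)$ be its trace.

\begin{lemma}\label{divergence}
We have $I(\Div(\xi))=0$.
\end{lemma}

\begin{proof}
The map $\Div$ is the restriction to the diagonal of
\[\mu\colon\Delta_\ast\O\otimes\pr_1^\ast\TT[-1]\xrightarrow{\ \delta_0\otimes1\ }\Delta_\ast\O\otimes\pr_1^\ast(\LL[1]\otimes\TT[-1])\xrightarrow{\ \textup{ev}\ }\Delta_\ast\O.\]
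So it suffices to show that $\eta\circ\mu=0$. By adjunction this is equivalent to $\pr_{1\ast}\mu=0$. By the projection formula, it is enough that $\pr_{1\ast}\delta_0\colon\O\to\LL[1]$ vanishes. This map is $\O$-linear, and it kills $1$ because $\delta_0$ is a derivation.
\end{proof}

\subsection{Proof of proposition \ref{primary}}

Call an \emph{exponential} a product
\[\bar f=\prod_j\tau_{i_j}(e^{a_jx})\prod_l\theta(e^{b_lx+c_ly}),\qquad 0\leq i_j\leq m,\]
with complex parameters. Its weight is $\sum a_j+\sum(b_l+c_l)$. Put
\[\mathsf R(z)=\sum_{k\geq-1}\frac{z^{k+1}}{(k+1)!}R_k,\qquad\mathsf L(z)=\sum_{k\geq-1}\frac{z^{k+1}}{(k+1)!}L_k.\]
The derivation $\mathsf R(z)$ satisfies
\begin{align*}
\mathsf R(z)\,\tau_i(e^{ax})&=a\,\tau_i(e^{(a+z)x}),\\
\mathsf R(z)\,\theta(e^{bx+cy})&=b\,\theta(e^{(b+z)x+cy})+c\,\theta(e^{bx+(c+z)y}).
\end{align*}
The beta integral gives
\begin{equation}\label{Lz}
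\mathsf L(z)=\mathsf R(z)+\int_0^z\theta(e^{sx+(z-s)y})\,ds.
\end{equation}

\begin{lemma}\label{ward}
If $\bar f$ is an exponential of weight $-z$, then $\int_{[M]^{\vir}}\mathsf L(z)\bar f=0$.
\end{lemma}

\begin{proof}
Suppose first that all the parameters are integers and that $z\geq0$. Let $f$ be the corresponding product of the functions \eqref{functions}, and put $h=fg^z\in H^0(\E\otimes\A)$.

Let $h'$ be the endomorphism of $\E\otimes\A$ obtained by differentiating the expression $h$ formally, with the rule $g'(e)=eg$. The element $h$ is built from $g^{\pm1}$ by $\O$-linear operations, namely compositions and traces. So the Leibniz rule and \eqref{MC} give $\delta h=h'\circ\kappa$. Explicitly,
\[h'(e)=f'(e)\,g^z+f\sum_{s=0}^{z-1}g^s\,e\,g^{z-s}.\]
As $h$ is homogeneous of degree $0$ in $g$, we have $h'(\id)=0$.

Let $(\Pi,\ell)\colon\E\to\TT[-1]\oplus\O$ be the inverse of $(\kappa,\id)$, and put $\xi=\Pi(h)$. By cyclicity of the trace,
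\[\Div(\xi)=\tr(\Pi h'\kappa)=\tr(h')-\ell(h'(\id))=f'(g^z)+f\sum_{s=0}^{z-1}\tr(g_L^sg_R^{z-s}\mid\E).\]
In the direction $e=g^z$, the derivative of $g^a$ is $ag^{a+z}$. Thus $f'(g^z)$ corresponds to $\mathsf R(z)\bar f$, and lemmas \ref{comparison} and \ref{divergence} give
\begin{equation}\label{Kward}
\int_{[M]^{\vir}}\Big(\mathsf R(z)\bar f+\bar f\sum_{s=0}^{z-1}\theta(e^{sx+(z-s)y})\Big)\td(T^{\vir})=0.
\end{equation}

The part of the bracket in $H^{2j}(M)$ is a polynomial of degree at most $j+1$ in the parameters of $\bar f$. The integer points with $z\geq0$ are Zariski dense, so \eqref{Kward} is a polynomial identity. We take its homogeneous part of degree $d+1$. This replaces the Todd class by $1$ and the sum by the integral in \eqref{Lz}, which proves the lemma.
\end{proof}

Now let $\bar f$ be an exponential of any weight $\nu$. By \eqref{bracket},
\[\langle\bar f\rangle_M=\int_{[M]^{\vir}}\tau_0(e^{-\nu x})\bar f.\]
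The same formula applies to $\mathsf L(z)\bar f$, which has weight $\nu+z$. Lemma \ref{ward} for the exponential $\tau_0(e^{-(\nu+z)x})\bar f$ therefore says that
\[\langle\mathsf L(z)\bar f\rangle_M=(\nu+z)\langle\bar f\rangle_M.\]
The right side is linear in $z$, so $\langle L_k\bar f\rangle_M=0$ for $k\geq1$. Every monomial of $\UU$ is a Taylor coefficient of an exponential. This proves proposition \ref{primary}. \qed

\section{Changes of coordinate}\label{sec: coordinates}

We call a linear functional $\lambda$ on $\UU_d$ \emph{primary} if it vanishes on $L_k(\UU_{d-k})$ for every $k\geq1$. We extend it by zero to the other degrees. By proposition \ref{primary}, $\langle\,\cdot\,\rangle_M$ is primary.

\subsection{The change of variables formula}

Let $\varphi(x)=x+O(x^2)$ be a power series. Define a ring automorphism $\varphi^\ast$ of the completion of $\UU$, and a Jacobian, by
\begin{gather*}
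\varphi^\ast\tau_i(h)=\tau_i(h(\varphi(x))),\qquad\varphi^\ast\theta(h)=\theta(h(\varphi(x),\varphi(y))),\\
J_\varphi=\exp\theta\Big(\log\frac{\varphi(x)-\varphi(y)}{x-y}\Big).
\end{gather*}

\begin{proposition}\label{change}
If $\lambda$ is primary, then $\lambda(J_\varphi\cdot\varphi^\ast D)=\lambda(D)$ for all $\varphi$ and $D$.
\end{proposition}

\begin{proof}
Put $\rho(\varphi)D=J_\varphi\cdot\varphi^\ast D$. Divided differences satisfy the chain rule, so $\rho(\varphi_1)\rho(\varphi_2)=\rho(\varphi_2\circ\varphi_1)$. On $\UU/\UU_{>d}$ this is an algebraic action of the connected group of series $\varphi$ modulo $x^{d+2}$. The derivative of $\rho(x+\varepsilon x^{k+1})$ at $\varepsilon=0$ is
\[R_k+\theta\Big(\frac{x^{k+1}-y^{k+1}}{x-y}\Big)=L_k.\]
These directions, for $k\geq1$, span the Lie algebra of the group. Hence $\lambda$ is invariant.
\end{proof}

The identity is polynomial in the coefficients of $\varphi$, so they may lie in any $\CC$-algebra.

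\subsection{A slice}

The expression $\mathsf e(u,w)$ in \eqref{genus} makes sense for any series $u(x,y)$ and $w_i(x)$ with constant term $1$. For primary $\lambda$, proposition \ref{change} gives
\begin{equation}\label{invariance}
\lambda(\mathsf e(u,w))=\lambda(\mathsf e(u^\varphi,w\circ\varphi)),\qquad u^\varphi=\frac{\varphi(x)-\varphi(y)}{x-y}\,u(\varphi(x),\varphi(y)).
\end{equation}
Write $\Phi(\lambda)\in\Lambda_d\otimes\CC$ for $\lambda(\mathsf e(u,w))$ when $u$ and $w$ are the universal series over $\Lambda$. The only condition imposed on these is $u(x,0)=1$.

\begin{proposition}\label{slice}
A primary functional $\lambda$ with $\Phi(\lambda)=0$ is zero.
\end{proposition}

\begin{proof}
Take arbitrary complex series $u$ and $w_i$ with constant term $1$. Let $\varphi$ be the compositional inverse of $x\,u(x,0)$. Then $u^\varphi(x,0)=1$, so the right side of \eqref{invariance} is a value of $\Phi(\lambda)$. Hence $\lambda(\mathsf e(u,w))=0$.

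The series $\log u$ and $\log w_i$ are arbitrary series without constant term. So $\lambda$ kills the exponential of every linear combination of the generators of $\UU$, and therefore it kills every monomial.
\end{proof}

\section{The cobordism ring}\label{sec: proofs}

Part (i) of theorem \ref{ring} follows from propositions \ref{primary} and \ref{slice}. We prove the other three parts in turn.

\subsection{Integrality}\label{subsec: integrality}

Suppose that $X$ has only $(p,p)$-cohomology. By Poincar\'e duality in topological $K$-theory, the Euler form is unimodular on $K^0_{\textup{top}}(X)$ modulo torsion. Choose bases $A_\alpha$ and $B_\alpha$ of this lattice with $\chi(A_\alpha,B_\beta)=\delta_{\alpha\beta}$, and put
\[N_\alpha=\pi_!(A_\alpha^\vee\otimes\FF)\in K^0_{\textup{top}}(M).\]
Since $X$ has no odd cohomology, Riemann--Roch gives $\ch(\FF)=\sum_\alpha\ch(N_\alpha)\otimes\ch(B_\alpha)$. It follows that
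\begin{equation}\label{kunneth}
\ch(\Ext)=\sum_{\alpha,\beta}\chi(B_\beta,B_\alpha)\,\ch(N_\alpha)\otimes\ch(N_\beta^\vee).
\end{equation}
Every class on $X$ is a sum of $(p,p)$-classes, so $\ch_k(N_\alpha)$ has type $(k,k)$. Hence, in terms of Chern roots,
\[\mathsf e(u,w)=\prod_{\alpha,\beta}\ \prod_{x\in N_\alpha,\,y\in N_\beta}u(x,y)^{\chi(B_\beta,B_\alpha)}\cdot\prod_i\prod_{x\in V_i}w_i(x).\]
Products over the roots of a virtual bundle are understood as quotients.

The series $\exp(-zR_{-1})\mathsf e(u,w)=\sum_jz^j\mathsf e_j$ is obtained by subtracting $z$ from every Chern root. The series $u$ and $w_i$ are units with coefficients in $\Lambda$. By the fundamental theorem on symmetric functions, each homogeneous part of $\mathsf e_j$ is therefore a polynomial over $\Lambda$ in the Chern classes of vector bundles on $M$. By \eqref{bracket},
\[\Phi(M)=\sum_j\int_{[M]^{\vir}}j!\,\ch_j(V_0)\,\mathsf e_j.\]
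The classes $j!\,\ch_j(V_0)$ and $[M]^{\vir}$ are integral, so $\Phi(M)\in\Lambda$. This proves (ii).

\subsection{Milnor spaces}\label{subsec: milnor}

Let $H$ be a Milnor space. Paths in its quiver have length at most $2$, so there are no relations among the relations. Hence $R\textup{Hom}(U',U)$, for two representations, is computed by the standard complex
\begin{equation}\label{standard}
\bigoplus_{\text{vertices }v}\textup{Hom}(U'_v,U_v)\to\bigoplus_{\text{arrows }v\to v'}\textup{Hom}(U'_v,U_{v'})\to\bigoplus_{\text{factors}}\textup{Hom}(U'_2,U_1).
\end{equation}
The space $H$ parametrizes the representations in which $\alpha\neq0$ and $\beta\neq0$ in every factor. For $U'=U$ in $H$, the first map is the infinitesimal action of the gauge group, and its kernel is the scalars. The second map is the derivative of the equations, and it is surjective. So the isomorphism required in definition \ref{def: linear} holds, and $[H]^{\vir}=[H]$.

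To place $H$ on a variety we use a theorem of Orlov \cite[Theorem 5.8]{Orl}: every proper dg category with a full exceptional collection embeds fully faithfully in the category of perfect complexes on an iterated projective bundle $X$. Applied to the derived category of our quiver with relations, this makes $H$ a linear moduli space on such an $X$, which has only $(p,p)$-cohomology. The bundles $U_v$ are the tautological classes attached to the images of the projective modules.

On $H_{a,b}$ put $s=c_1(U_1)$ and $t=c_1(U_2)$. For a series $h$ with $h(0,0)=0$, the complex \eqref{standard} gives
\[\theta(h)=h(s,s)+h(t,t)-(a+1)h(s,0)-(b+1)h(0,t)+h(s,t).\]
On a product, $\theta(h)$ is the sum of these expressions over the factors. The classes $\tau_{i,k}$ with $k\geq1$ are additive in the same way. As $V_0=\O$, it follows that $\Phi$ is multiplicative on Milnor spaces. Using $u(x,0)=1$, we get
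\[\Phi(H_{a,b})=\int_{H_{a,b}}\frac{u(s,s)\,u(t,t)\,u(s,t)}{u(0,t)^{b+1}}.\]

We compute this modulo decomposable elements of $\Lambda$. Let $a\geq2$ and $k=a+b-1$, and put $\sigma_k=\sum_{j=1}^ku_{k-j,j}$. Since $k>b$, we have $t^k=0$. Hence
\[\Phi(H_{a,b})\equiv\sigma_k\int_{H_{a,b}}s^k+\sum_{j=1}^ku_{k-j,j}\int_{H_{a,b}}s^{k-j}t^j.\]
The integral of $s^{k-j}t^j$ is $(-1)^j$ for $j\in\{b-1,b\}$, and is zero otherwise. So
\begin{align*}
\Phi(H_{k+1,0})&\equiv\sigma_k,\\
\Phi(H_{k,1})&\equiv\sigma_k-u_{k-1,1}&&(k\geq2),\\
\Phi(H_{k+1-b,b})&\equiv(-1)^b(u_{k-b,b}-u_{k-b+1,b-1})&&(2\leq b\leq k-1).
\end{align*}
On $P_{i,k}$ the integrand has the extra factor $w_i(s)$, so
\[\Phi(P_{i,k})\equiv\sigma_k+w_{ik}.\]

Integer combinations of these $k+m$ linear forms give, in succession,
\[u_{k-1,1},\ u_{k-2,2},\ \dots,\ u_{1,k-1},\ u_{0,k},\ w_{1k},\ \dots,\ w_{mk}.\]
Thus the forms are a $\ZZ$-basis of the indecomposables of degree $k$. This proves (iii).

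\subsection{The map to complex cobordism}

Let $\exp_G$ and $\log_G$ be the exponential and the logarithm of $G$. The cobordism class with given Chern numbers is the Hirzebruch genus with characteristic series $x/\exp_G(x)$. Since $T^{\vir}=\O-\E$, the virtual cobordism class of $M$ is
\[\int_{[M]^{\vir}}\mathsf e(u,1),\qquad u=\frac{\exp_G(x-y)}{x-y}.\]
The integrand has weight $0$, so the integral equals $\langle\mathsf e(u,1)\rangle_M$. Now apply \eqref{invariance} with $\varphi=\log_G$. We have $u^\varphi=(x-_Gy)/(x-y)$. This series has coefficients in $MU_\ast$ and satisfies $u^\varphi(x,0)=1$. This proves (iv), and completes the proof of theorem \ref{ring}. \qed

\subsection{Proof of theorems \ref{splitting} and \ref{complete}}

By theorem \ref{ring}(iii), the genera of the Milnor spaces of dimension $d$ form a $\ZZ$-basis of $\Lambda_d$. Let $\lambda$ be any primary functional, and write $\Phi(\lambda)=\sum n_H\Phi(H)$. Each functional $\int_H$ is primary by proposition \ref{primary}. So proposition \ref{slice} gives
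\begin{equation}\label{expansion}
\lambda=\sum_Hn_H\int_H\qquad\text{on }\UU_d.
\end{equation}

Theorem \ref{splitting} is the case $\lambda=\langle\,\cdot\,\rangle_M$, restricted to weight $0$. In the $(p,p)$ case the $n_H$ are integers, by theorem \ref{ring}(ii).

In theorem \ref{complete}, (c) implies (a) by proposition \ref{primary}. Also (a) implies (b), since Milnor spaces are linear moduli spaces. If (b) holds, then by \eqref{expansion} every primary functional vanishes on $D$. The primary functionals are the annihilator of the subspace in (c), so $D$ lies in that subspace. \qed

\section{Riemann--Roch without denominators}\label{sec: RR}

\subsection{Proof of theorem \ref{RR}}

The virtual Riemann--Roch theorem \cite{FG,CFK} says that
\[\chi(M,W\otimes\O^{\vir})=\int_{[M]^{\vir}}\ch(W)\,\td(T^{\vir}),\qquad\td(T^{\vir})=\exp\theta\Big(\log\frac{1-e^{y-x}}{x-y}\Big).\]
The integrand has weight $0$, so the integral equals $\langle\ch(W)\,\td(T^{\vir})\rangle_M$. We apply proposition \ref{change} with $\varphi(x)=\log(1+x)$. Then $\varphi^\ast\ch(W)=\zeta(W)$. Moreover $J_\varphi\cdot\varphi^\ast\td(T^{\vir})=\mathsf J$, because
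\[\frac1{x-y}\Big(1-\frac{1+y}{1+x}\Big)=\frac1{1+x}.\]
Hence $\chi(M,W\otimes\O^{\vir})=\langle Q\rangle_M$, where $Q=\zeta(W)\mathsf J$.

It remains to see that the degree $d$ part $Q_d$ has weight $0$. The derivation $R_{-1}+R_0$ is induced by the vector field $(1+x)\partial_x$. It kills $\zeta(W)$, because $\ch(W)$ has weight $0$. It multiplies $\mathsf J$ by $-\theta_{0,0}=d-1$. So
\begin{equation}\label{eigen}
(R_{-1}+R_0)Q=(d-1)Q.
\end{equation}
Since $R_0$ is the grading operator, the degree $d-1$ part of \eqref{eigen} is $R_{-1}Q_d=0$. This proves \eqref{eq: RR}.

For \eqref{eq: chiy}, let $t$ be a formal variable and take $W=\sum_b(-t)^b\wedge^b\Omega^{\vir}$. Then
\[\ch(W)=(1-t)\exp\big(-\theta(\log(1-te^{y-x}))\big).\]
The same change of coordinate gives $\chi(M,W\otimes\O^{\vir})=\langle Q\rangle_M$, where now
\begin{align*}
Q&=(1-t)\exp\big(-\theta(\log(1-t+x-ty))\big)\\
&=(1-t)^d\exp\Big(-\theta\Big(\log\Big(1+\frac{x-ty}{1-t}\Big)\Big)\Big).
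\end{align*}
The first expression shows that \eqref{eigen} holds again, so $Q_d$ has weight $0$. The second shows that $Q_d$ is the degree $d$ part of $\exp(-\theta(\log(1+x-ty)))$. By the definition of the $\theta_{a,b}$, this is
\[\sum_bt^b\,\Delta^\ast[c_d(-\Ext)]_{d-b,b}.\]
Comparing powers of $t$ proves \eqref{eq: chiy}. \qed

\begin{proof}[Proof of corollary \ref{SV}]
By \eqref{kunneth}, we have $\theta_{a,0}=a!\,\ch_a(R\pi_\ast\RHom(F,\FF))$. Hence $\mathsf J=c(-R\pi_\ast\RHom(F,\FF))$. Now apply \eqref{eq: RR} with $E_1=E$ and $W=\det V_1$.
\end{proof}

\subsection{The cubic 3-fold}

We end with a check in which the Hodge degrees matter. Let $X$ be a cubic 3-fold with hyperplane class $H$, and let $\beta$ be the line class. Then $M=P_1(X,\beta)$ is the Fano surface of lines. We use the notation and the descendents of \cite[Sections 4 and 5]{Mor}. Thus $c_1$ and $c_2$ are the Chern classes of the tautological bundle, with $\int c_1^2=45$ and $\int c_2=27$.

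The contribution of $H^3(X)$ to $\theta_{1,0}$ is the pullback $\vartheta=-\frac23c_1$ of the theta divisor of the intermediate Jacobian. Since $\ch_3(\gamma)=\frac12c_1\ch_2(\gamma)$ for $\gamma\in H^3(X)$, we find
\begin{align*}
\theta_{1,0}&=\tfrac13\ch_2(H^2)+\vartheta=-c_1,\\
\tfrac12\theta_{2,0}&=\tfrac13\ch_3(H^2)+\tfrac13\ch_2(H^3)+\tfrac12c_1\vartheta=-\tfrac16c_1^2-\tfrac13c_2.
\end{align*}
Formula \eqref{eq: RR} with $W=\O$ gives
\[\chi(\O_M)=\int_M\big(\tfrac12\theta_{1,0}^2+\tfrac12\theta_{2,0}\big)=\frac{45-27}{3}=6.\]
This agrees with $1-h^{0,1}+h^{0,2}=1-5+10$.

\end{document}
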